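\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{hypothesis}[thm]{Hypothesis}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cyc}{\mathrm{cyc}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}
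\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Finitely generated Mordell--Weil groups over semisimple $p$-adic Lie extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an elliptic curve over a number field $K$, and let $\fg$ be a split semisimple Lie algebra. For infinitely many primes $p$, we construct a finitely ramified $p$-adic Lie extension of $K$ with Lie algebra $\fg$ over which the Mordell--Weil group of $E$ is finitely generated. Nothing is assumed about the rank or the Tate--Shafarevich group of $E$. The construction applies to abelian varieties at suitable ordinary primes, and when the cyclotomic Selmer group is cotorsion with $\mu=0$ the cyclotomic $\Z_p$-extension can be adjoined. We deduce that Hilbert's tenth problem is unsolvable over the rings of integers of some finitely ramified extensions of $\Q$ with Lie algebra $\fg$.
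\end{abstract}

\maketitle

\section{Introduction}
This paper uses Ramakrishna's method of auxiliary primes to construct finitely ramified $p$-adic Lie extensions, with semisimple Lie algebra, over which the Mordell--Weil theorem continues to hold for a given abelian variety. The question of when it holds in an infinite tower goes back to Mazur \cite{Maz}, who studied $\Z_p$-extensions. By Kato \cite{Kat} and Rohrlich \cite{Roh}, it holds for elliptic curves over $\Q$ in all finitely ramified abelian extensions of $\Q$.

In non-commutative towers the general results are upper bounds, due to Harris \cite{Har} and refined by Delbourgo--Lei \cite{DL}, Hung--Lim \cite{HL} and Ray \cite{Ray}. We recall Ray's version. Let $E/K$ be an elliptic curve with good ordinary reduction above $p \geq 5$. Let $L/K$ be a finitely ramified extension containing the cyclotomic $\Z_p$-extension $K_{\cyc}$, with uniform Galois group of dimension $D$ and layers $L_k$. Then, under a standard torsion hypothesis on the Selmer group over $L$,
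\begin{equation}\label{old}
\rk E(L_k) \leq \lambda\, p^{k(D-1)}+ \delta\,\bigl(p^{k(D-1)}-p^{k(D-2)}\bigr),
\end{equation}
where $\lambda$ is the cyclotomic $\lambda$-invariant of $E/K$ and $\delta \geq 0$ counts certain ramified primes. For $D \geq 2$ the right side is bounded only if $\lambda=\delta=0$, and then all the ranks are zero. In another direction, Mazur and Rubin \cite{MR} construct many cyclic extensions in which an abelian variety acquires no new points, but iterating their construction introduces infinitely many ramified primes. (See \cite{PR}, \cite{FN} and \cite{Lim} for recent work on finite extensions and on $\Z_p^2$-extensions.) As far as we know, it has remained open whether even one elliptic curve of positive rank has bounded rank in a finitely ramified $p$-adic Lie extension whose Lie algebra is not solvable.

We show that every elliptic curve does. Let $\fg$ be a split semisimple Lie algebra over $\Q$. Fix a Chevalley lattice in it, write $\fg_R$ for the base change of this lattice to a ring $R$, and consider the congruence subgroups
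\[
\Gamma_n= \exp(p^n \ad \fg_{\Z_p}) \subset \mathrm{GL}(\fg_{\Z_p}).
\]
\begin{thm}\label{main}
Let $A$ be a non-zero abelian variety over a number field $K$. Let $p$ be a prime, sufficiently large in terms of $A/K$ and $\fg$, such that
\begin{enumerate}
\item[(a)] at each place $v \mid p$, $A$ has good ordinary reduction, and the number of points of the reduction over the residue field is prime to $p$;
\item[(b)] some element of $\Gal(\overline{\Q}/\Q)$ acts as $-1$ on the $p$-torsion of $\Res_{K/\Q}A$.
\end{enumerate}
Then the following hold for all sufficiently large $n$.
\begin{enumerate}
\item There is a finitely ramified, totally real Galois extension $L/\Q$ with $\Gal(L/\Q) \cong \Gal(KL/K) \cong \Gamma_n$ such that $A(KL)$ is finitely generated. The $\Z_p$-corank of $\Sel_{p^\infty}(A/F)$ is bounded as $F$ runs over the finite extensions of $K$ in $KL$.
\item If $\Sel_{p^\infty}(A/K_{\cyc})$ is cofinitely generated over $\Z_p$, then there is an extension $L \supset \Q_{\cyc}$ with the same properties and with Galois group $\Gamma_n \times \Z_p$.
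\end{enumerate}
\end{thm}
\begin{cor}\label{ell}
For every elliptic curve over every number field, and every $\fg$, the conclusion of Theorem \ref{main}(1) holds for a set of primes $p$ of positive lower density.
\end{cor}
For $\fg= \mathfrak{sl}_N$ the group in part (2) is an open subgroup of $\mathrm{GL}_N(\Z_p)$. If $A$ is an elliptic curve of positive rank, \eqref{old} then gives a bound of order $p^{k(N^2-1)}$, whereas the ranks are in fact bounded. We stress that our towers are built to suit $A$. The theorem says nothing about a tower given in advance, such as $K(A[p^\infty])$.

It is known that $\Z$ is diophantine in the ring of integers of every finitely ramified \emph{abelian} extension of $\Q$ (see \cite[\S 1]{MRS}). Combining Theorem \ref{main} with the main result of \cite{MRS}, we get examples with semisimple Galois group.
\begin{cor}\label{h10}
For every $\fg$ and infinitely many $p$, there is a finitely ramified Galois extension $L/\Q$, with group $\Gamma_n$ for some $n$, such that $\Z$ is diophantine in $\cO_L$. In particular Hilbert's tenth problem over $\cO_L$ is unsolvable.
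\end{cor}

The proof has three steps. In \S\ref{group} we show that if the rank grows anywhere above the abelian layer $\Gamma_n/\Gamma_{2n}$, then a mod $p$ Selmer group in some \emph{cyclic} subextension of that layer contains a long Jordan block. This replaces infinitely many conditions by finitely many. In \S\ref{lifting} we show that a suitably ramified abelian layer extends to a finitely ramified $\Gamma_n$-extension. In \S\ref{forcing} we choose the abelian layer so that no long Jordan block occurs, in any of the cyclic subextensions.

Several of the techniques are borrowed. Auxiliary primes attached to a root are due to Ramakrishna \cite{Ram1, Ram2}, and to Patrikis \cite{Pat1, Pat2} for general groups. Hamblen and Ramakrishna \cite{HR} introduced such primes congruent to $1$ modulo $p$, and we prescribe their linking numbers as Labute does in \cite{Lab}. Letting new primes ramify only modulo a high power of $p$, so that their effect is linear, is the idea of the relative method of Fakhruddin--Khare--Patrikis \cite{FKP}. Silent primes come from \cite{MR}. Lemma \ref{recip} describes the variation of a Cassels--Tate pairing by Frobenius elements, in the spirit of Smith \cite{Smi}, and the weights in \S\ref{group} are a variant of Lazard's filtrations \cite{Laz}.

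\section{Review of Selmer groups}\label{review}
Until \S\ref{application}, $A$ is a non-zero abelian variety over $\Q$. We write $G_F$ for the absolute Galois group of a field $F$, and $c_\infty \in G_\Q$ for a complex conjugation. For a finite $\Fp[G_\Q]$-module $N$ we set $N^\vee= \Hom(N, \Fp)$ and $N^*= \Hom(N, \mu_p)$, and we write $\mu_p$ additively.

Suppose $A$ has good ordinary reduction at an odd prime $p$. For a submodule $M \subset A[p]$, let $M^+$ be the kernel of reduction on $M$, and let $M^-=M/M^+$. Inertia at $p$ acts on $M^+$ by the cyclotomic character and trivially on $M^-$. So $M^+$ is spanned by the $(\sigma-1)M$ with $\sigma$ in inertia, and is preserved by all maps of Galois modules.
\begin{lemma}\label{balanced}
For all sufficiently large $p$, the module $A[p]$ is semisimple, and each submodule $M$ satisfies $\dim M^{c_\infty=1}= \frac12 \dim M$. If $p$ is ordinary, then also $\dim M^+= \frac12 \dim M$.
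\end{lemma}
\begin{proof}
For large $p$, $A[p]$ is semisimple and $\End_{G_\Q}(A[p])= \End(A) \otimes \Fp$, by Faltings and Zarhin \cite[\S 5.4]{Zar}. Hence $M= \epsilon A[p]$ for an idempotent $\epsilon \in \End(A) \otimes \Z_p$. Since $H_1(A(\mathbb{C}), \mathbb{R}) \cong \Lie(A) \otimes \mathbb{C}$ compatibly with conjugation, an endomorphism of $A$ has the same trace on each eigenspace of $c_\infty$ in $T_pA$ as on $\Lie(A)$. If $p$ is ordinary it has this trace on the Tate module of the formal group as well, that group being of multiplicative type. Extend linearly and apply this to $\epsilon$.
\end{proof}
Call a prime $q \neq p$ \emph{silent} if $A(\Q_q)[p]=0$. The following is in force until \S\ref{application}.
\begin{hypothesis}\label{hyp}
\begin{enumerate}
\item $p \geq 5$, the conclusions of Lemma \ref{balanced} hold, $A$ has a polarization of degree prime to $p$, and all primes of bad reduction are silent.
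\item $A$ has good ordinary reduction $\tilde{A}$ at $p$, and $p \nmid \#\tilde{A}(\Fp)$.
\item Some element of $G_\Q$ acts as $-1$ on $A[p]$.
\end{enumerate}
\end{hypothesis}
Condition (1) holds for all large $p$. Let $\Sigma$ consist of $p$ and the primes of bad reduction.

A \emph{standard module} is one of the form $N= M \otimes W$, where $M$ is isomorphic to a submodule of $A[p]$, and $W$ is a finite $\Fp[G_\Q]$-module on which $G_\Q$ acts through a $p$-group, unramified outside $p$ and the silent primes. Put $N^\pm= M^\pm \otimes W$. Since $A[p]^* \cong A[p]$, the dual $N^*$ is standard, and $(N^*)^+$ is the annihilator of $N^+$. D\'evissage, local duality and the local Euler characteristic formula give
\begin{equation}\label{local}
H^i(\Q_q, N)=0 \ \text{ for $q$ silent and all $i$}, \qquad H^0(\Q_p, N^\pm)= H^2(\Q_p, N^\pm)=0.
\end{equation}
Let $\Sel(N) \subset H^1(\Q, N)$ be the group of classes that are unramified at all primes other than $p$ and have trivial image in $H^1(\Q_p, N^-)$.
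\begin{lemma}\label{selmer}
\begin{enumerate}
\item $\#\Sel(N)= \#\Sel(N^*)$.
\item The functor $W \mapsto \Sel(M \otimes W)$ is left exact.
\item Let $F/\Q$ be a finite Galois $p$-extension, unramified outside $p$ and the silent primes, and let $W$ be a finite $\Fp[\Gal(F/\Q)]$-module. Then, functorially in $W$,
\[
\Sel(A[p] \otimes W)= \Hom_{G_\Q}(W^\vee, \Sel_p(A/F)).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The local conditions for $N$ and $N^*$ are orthogonal complements. In Wiles's formula \cite[8.7.9]{NSW} for $\#\Sel(N)/\#\Sel(N^*)$, the prime $p$ contributes $\#N^+$, the real place contributes $1/\#N^{c_\infty=1}$, and all other factors are $1$. So (1) follows from Lemma \ref{balanced}.

For (2), note that standard modules have no global invariants. An injection of modules $W$ induces injections on $H^1(\Q_p, M^- \otimes W)$, by \eqref{local}, and on the cohomology of inertia at non-silent primes $q \neq p$, where the modules are unramified. The claim follows.

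For (3), we have $A(F)[p]=0$, so restriction identifies $H^1(\Q, A[p] \otimes W)$ with the invariants in $H^1(F, A[p]) \otimes W$. We compare local conditions. Above silent primes all local cohomology vanishes. Above other primes $q \neq p$, both conditions require vanishing on inertia. Let $w \mid p$, with residue field $k_w$. The map $A(F_w)/p \to H^1(F_w, A[p]^-)$ factors through $\tilde{A}(k_w)/p=0$. Both $A(F_w)/p$ and $H^1(F_w, A[p]^+)$ have dimension $[F_w:\Q_p] \dim A$, so the Kummer image is the whole kernel of $H^1(F_w, A[p]) \to H^1(F_w, A[p]^-)$. Finally, restriction from $\Q_p$ to $F_w$ is injective on the cohomology of $A[p]^- \otimes W$, since $H^0(F_w, A[p]^-)=0$.
\end{proof}
Let $R_m= \Fp[X]/X^m$. For a homomorphism $\psi$ from a group to $\Z/p^n$, and for $m \leq p^n$, let $R_m(\psi)$ be $R_m$ with $g$ acting by $(1+X)^{\psi(g)}$. We abbreviate $M_m(\psi)= M \otimes R_m(\psi)$.
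\begin{defn}
A class in $\Sel(M_m(\psi))$ is \emph{primitive} if its reduction modulo $X$ is non-zero in $\Sel(M)$.
\end{defn}
If $\psi$ is surjective, then $R_m(\psi)^\vee$ has a one-dimensional socle. So under Lemma \ref{selmer}(3), primitive classes correspond to \emph{injections} $R_m(\psi)^\vee \to \Sel_p(A/F)$.

\section{Some group theory}\label{group}
From now on $p$ is so large that the Killing form of $\fg_{\Fp}$ is non-degenerate. We identify $\fg_{\Z_p}$ with its image under $\ad$. Let $\cG$ be $\Gamma_n$ or $\Gamma_n \times \Z_p$, of dimension $D$, and let $\cG_k= \cG^{p^k}$. The group $\cG$ is uniform, and we use the following standard facts \cite[Chapters 3, 4, 9]{DDMS}.
\begin{itemize}
\item $\Gamma_n^{p^k}= \Gamma_{n+k}$, and $p^{-n}\log$ induces an isomorphism $\Gamma_n/\Gamma_{2n} \cong \fg_{\Z/p^n}$.
\item For $k \geq n$, the group $\cG_{k-n}/\cG_k$ is central in $\cG/\cG_k$, and $g \mapsto g^{p^{k-n}}$ induces an isomorphism onto it from $\cG/\cG_n \cong (\Z/p^n)^D$.
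\item If $g_1, \ldots, g_D$ lift a basis of $\cG/\cG_n$, then every element of $\cG_k$ has the form $g_1^{a_1} \cdots g_D^{a_D}$ with $a_i \in p^k \Z_p$.
\end{itemize}
\begin{prop}\label{lattice}
Let $1 \leq m \leq p^n/2$. Let $P$ be a free $\Z_p$-module of finite rank on which $\cG$ acts through a finite quotient, with $\cG_n$ acting non-trivially. Then there are a surjection $\psi \colon \cG \to \Z/p^n$ and an equivariant surjection $P \to R_m(\psi)$.
\end{prop}
\begin{proof}
Let $\cO$ be the ring of integers of a sufficiently large finite extension of $\Q_p$. Choose an absolutely irreducible quotient $V$ of $P \otimes \cO[1/p]$ on which $\cG_n$ acts non-trivially, and let $k>n$ be minimal such that $\cG_k$ acts trivially on $V$. By Schur's lemma there are a primitive $p^n$-th root of unity $\xi$ and a surjection $\psi \colon \cG \to \Z/p^n$ such that $g^{p^{k-n}}$ acts on $V$ as $\xi^{\psi(g)}$. Choose $g_1, \ldots, g_D$ as above with $\psi(g_1)=1$ and $\psi(g_i)=0$ for $i>1$.

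Let $\pi= \zeta-1$, where $\zeta$ is a primitive $p^k$-th root of unity. In $\End(V)$ put
\[
b_0=p, \qquad b_i= g_i-1 \ (i \geq 1), \qquad u_1= b_1/\pi, \qquad u_i= b_i/\pi^m \ (i>1).
\]
The eigenvalues of $g_1$ are primitive $p^k$-th roots of unity, so those of $u_1$ are units. For $i>1$ the eigenvalues of $g_i$ are $p^{k-n}$-th roots of unity, hence congruent to $1$ modulo $\pi^{p^n}$, so those of $u_i$ are integral. Also $\pi^{2m} \mid p$. By Cayley--Hamilton, the $\cO$-span $\Lambda$ of the ordered monomials $u_1^{a_1} \cdots u_D^{a_D}$ is finitely generated.

We claim that $\Lambda$ is a ring. Give the letters $b_0, b_1, b_2, \ldots, b_D$ the \emph{weights} $2m, 1, m, \ldots, m$ and the \emph{lengths} $3, 1, 1, \ldots, 1$, and extend both additively to words. For $i, j \geq 1$ we have $b_jb_i-b_ib_j= (g-1)g_ig_j$ with $g \in \cG_n$. On $V$, the element $g$ is a product of non-negative integer powers of the elements
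\[
(1+b_l)^{p^n} \in 1+b_l^{p^n}+b_0 \Z[b_l].
\]
So $b_jb_i-b_ib_j$ is an integer combination of words of weight at least $2m$ and length at least $3$. Thus exchanging two adjacent letters changes a word by a combination of longer words of no smaller weight. Words tend to $0$ uniformly as their length grows, because the letters lie in the radical of $\Z_p[\cG/\cG_k]$. Hence a word of weight $w$ is a limit of combinations of ordered words of weight at least $w$, and so lies in $\pi^w \Lambda$. This says that every monomial in the $u_i$ lies in $\Lambda$, proving the claim.

Let $\bar{P}$ be the image of $P$ in $V$, and let $V_0= \Lambda \bar{P}$. This is a non-zero finitely generated $\cO$-module, stable under $\Lambda$, and $\bar{P} \not\subset \pi V_0$. The elements $p, b_1^m, b_2, \ldots, b_D$ kill $V_0/\pi^m V_0$. Hence so does the kernel $\mathfrak{a}$ of the surjection $\Z_p[\cG] \to R_m$ given by $g \mapsto (1+X)^{\psi(g)}$. On the other hand $u_1$ is an automorphism of $V_0$, so
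\[
b_1^{m-1} \bar{P}= \pi^{m-1}u_1^{m-1} \bar{P} \not\subset \pi^m V_0.
\]
Therefore the $R_m$-module $P/\mathfrak{a}P$ is not killed by $X^{m-1}$, and it has $R_m$ as a direct summand.
\end{proof}

\section{Lifting the trivial representation}\label{lifting}
In this section we construct finitely ramified $\Gamma_n$-extensions of $\Q$ while keeping control of the abelian layer $\Gamma_n/\Gamma_{2n}$. We take $\fg$ simple until the end of \S\ref{axiomatics}.

\subsection{Root triples}
A \emph{root triple} $(H, U, \alpha)$ in $\fg_{\overline{\Q}}$ is obtained as follows. Take a Cartan subalgebra $\ft$, a long root $\alpha$ of $\ft$, a non-zero vector $U$ in its root space, and $H \in \ft$ with $\alpha(H)=1$ and $\beta(H) \neq 1$ for all other roots $\beta$. We regard $\alpha$ as a linear form on $\fg_{\overline{\Q}}$ that vanishes on all root spaces. The following lemma is closely related to Kostant's description of $\wedge^2 \fg$ in \cite{Kos}.
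\begin{lemma}\label{inner}
Let $\varphi \in \End(\fg_{\overline{\Q}})$ and $Y \in \fg_{\overline{\Q}}$. If $\alpha(\varphi H+Y)=0$ for all root triples, then $Y=0$ and $\varphi= \ad Z$ for some $Z$.
\end{lemma}
\begin{proof}
The pair $(-H, -\alpha)$ also belongs to a root triple, so $\alpha(Y)= \alpha(\varphi H)=0$. The forms $\alpha$ span the dual of $\fg_{\overline{\Q}}$, so $Y=0$. For fixed $\ft$ and $\alpha$ the possible $H$ span $\ft$, and the long roots span the dual of $\ft$. Hence, if $\kappa$ is the Killing form, $\kappa(\varphi\, \cdot, \cdot)$ belongs to the space $\Omega$ of bilinear forms that vanish on $\ft \times \ft$ for every Cartan subalgebra $\ft$. Such forms are alternating, since semisimple elements are dense. We must show that $\Omega$ equals its subspace $\Omega_0$ of forms $\kappa(Z, [\cdot, \cdot])$.

Fix $\ft$, with root vectors $E_\beta$, and let $\omega \in \Omega$. For $H, H' \in \ft$ and any $E$ we have
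\[
\omega(e^{\varepsilon \ad E}H,\, e^{\varepsilon \ad E}H')=0.
\]
For $E=E_\beta$, the coefficient of $\varepsilon$ shows that $\omega(E_\beta, \cdot)|_{\ft}$ is a multiple of $\beta$. After subtracting an element of $\Omega_0$ we may therefore assume $\omega(\ft, \cdot)=0$. For $E= E_\beta+E_\gamma$, the coefficient of $\varepsilon^2$ then gives
\[
\bigl(\beta(H) \gamma(H')- \gamma(H) \beta(H')\bigr)\, \omega(E_\beta, E_\gamma)=0.
\]
So $\omega(E_\beta, E_\gamma)=0$ unless $\gamma=-\beta$, and $\omega$ is invariant under the maximal torus. Thus that torus, and hence the whole adjoint group, acts trivially on $\Omega/\Omega_0$. By complete reducibility $\Omega_0$ has a complement consisting of invariant forms. These are multiples of $\kappa$ and are alternating, so they vanish.
\end{proof}
\begin{lemma}\label{triples}
There is a finite set $\cA$ of root triples defined over $\Q$ that, for all large $p$, are $p$-integral and have the following properties modulo $p$.
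\begin{enumerate}
\item For $(H, U, \alpha) \in \cA$, the kernel of $\ad H-1$ is the line $\Fp U$, this line is a complement to $\im(\ad H-1)$, and $[Z, U] \equiv \alpha(Z)U$ modulo $\im(\ad H-1)$ for all $Z$.
\item Let $\mu \in \fg_{\Fp}^\vee$ be non-zero, and let $(\varphi, Y) \in \End(\fg_{\Fp}) \times \fg_{\Fp}$ not be of the form $(\ad Z, 0)$. Then $\mu(U)\, \alpha(\varphi H+Y) \neq 0$ for some triple in $\cA$.
\item For each non-zero $\mu \in \fg_{\Fp}^\vee$, we have $\mu(U) \mu(H) \neq 0$ for some triple in $\cA$.
\end{enumerate}
\end{lemma}
\begin{proof}
All pairs $(\ft, \alpha)$ are conjugate, so root triples are parametrized by an irreducible variety with dense rational points. Let $\mu$ and $(\varphi, Y)$ be as in (2), but over $\overline{\Q}$. Neither $\mu(U)$ nor, by Lemma \ref{inner}, $\alpha(\varphi H+Y)$ vanishes identically on this variety. So the bihomogeneous forms $\mu(U)\, \alpha(\varphi H+Y)$, indexed by the rational triples, have no common zero on
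\[
\mathbb{P}(\fg^\vee) \times \mathbb{P}\bigl((\End(\fg)/\ad \fg) \oplus \fg\bigr).
\]
The same is true of finitely many of them, and then of their reductions modulo all large $p$. This defines $\cA$ and proves (2). Property (1) holds over $\Q$, hence modulo large $p$. For (3), apply (2) with $Y=0$ and $\varphi= \mu(\cdot) Z_0$ for any $Z_0 \neq 0$. This $\varphi$ has rank one, whereas $\ad Z$ is skew for the Killing form and so has even rank.
\end{proof}
We assume from now on that $p$ is large enough for Lemma \ref{triples}.

\subsection{Axiomatics}\label{axiomatics}
\begin{defn}
A \emph{diagram} is a finite set $I$, together with triples $(H_i, U_i, \alpha_i) \in \cA$ and elements $s_i, l_{ij} \in \Z_p$ for $i, j \in I$, such that $l_{ii}=0$, the $s_iU_i$ span $\fg_{\Z_p}$, and
\[
H_i= \sum_j l_{ij}s_jU_j \quad \text{for all } i.
\]
It is \emph{unobstructed} if the linear map $J \colon \fg_{\Fp} \oplus (\Fp \oplus \fg_{\Fp})^I \to \fg_{\Fp}^I$ given by
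\[
J\bigl(Y, (a_j, V_j)_j\bigr)_i= (\ad H_i-1)V_i+ \Bigl[Y+ \sum_j l_{ij}D_j,\ U_i\Bigr], \qquad D_j= a_jU_j+s_jV_j,
\]
is surjective.
\end{defn}
\begin{lemma}\label{complete}
Every diagram can be enlarged to an unobstructed one by adding vertices with $s_i=0$.
\end{lemma}
\begin{proof}
Suppose $J$ is not surjective. We add one vertex so as to lower the dimension of the cokernel.

For $Z \in \fg_{\Fp}$ and $z \in \Fp^I$, the vector with $Y=0$, $a_j=-z_js_j$ and $V_j= [Z, U_j]+z_jU_j$ lies in $\ker J$. Call such vectors trivial. They form a space of dimension $\dim \fg+ \#I$, which is the difference between the dimensions of the source and the target of $J$. So $\ker J$ contains a non-trivial vector $v= (Y, (a_j, V_j)_j)$.

Let $\xi= (\xi_i)$ be a non-zero linear form vanishing on $\im J$. If we had $\xi_i([\fg_{\Fp}, U_i])=0$ for all $i$, then each $\xi_i$ would kill $\im(\ad H_i-1)$ and $U_i= [H_i, U_i]$, and so be zero. Hence $\mu= \xi_{i_0}([\cdot, U_{i_0}])$ is non-zero for some $i_0$.

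We claim that there are $(H, U, \alpha) \in \cA$ and $l \in \Fp^I$ with
\[
\mu(U) \neq 0, \qquad \sum_j l_js_jU_j=H, \qquad \alpha\Bigl(Y+ \sum_j l_jD_j\Bigr) \neq 0.
\]
Suppose first that some $l'$ has $\sum l'_js_jU_j=0$ but $Y'= \sum l'_jD_j \neq 0$. Choose the triple by applying Lemma \ref{triples}(2) to $(0, Y')$, and take any $l$ satisfying the middle equation. Then $l$ or $l+l'$ works. Otherwise $D_j= \varphi(s_jU_j)$ for a linear map $\varphi$, and Lemma \ref{triples}(2) proves the claim unless $(\varphi, Y)= (\ad Z, 0)$. In that case, after subtracting a trivial vector, we have $Y=0$ and $D_j=0$ for all $j$. Then $(\ad H_j-1)V_j=0$, so $V_j=z_jU_j$ and $a_j=-z_js_j$ for some $z_j$. This makes $v$ trivial, a contradiction.

Lift $l$ to $\Z_p^I$ so that the middle equation holds exactly. Add a vertex $*$ with triple $(H, U, \alpha)$, and put $s_*=0$, $l_{*j}=l_j$, $l_{i_0*}=1$, and $l_{i*}=0$ for $i \neq i_0$. Consider a vector in the new kernel. Applying $\xi$ shows that $a_*=0$, so its old coordinates lie in $\ker J$. By Lemma \ref{triples}(1), the equation at $*$ imposes on them the condition $\alpha(Y+ \sum l_jD_j)=0$, which $v$ violates, and then determines $V_*$ modulo $\Fp U$. So the dimension of the kernel is unchanged, and that of the cokernel drops by one.
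\end{proof}
Fix $n$. Let $\chi_0 \colon G_\Q \to \Z_p$ be $p^{-1} \log$ of the cyclotomic character. Each prime $q \equiv 1 \pmod{p^n}$ that we use comes with a decomposition group and a surjection $\chi_q \colon G_\Q \to \Z/p^n$ unramified outside $q$. In the decomposition group we choose an inertia element $\tau_q$ and an arithmetic Frobenius $\sigma_q$, with $\chi_q(\tau_q)=1$ and $\chi_q(\sigma_q)=0$.
\begin{defn}
Distinct primes $(q_i)_{i \in I}$ \emph{realize} a diagram if $q_i \equiv 1+p^n \pmod{p^{2n}}$ and $\chi_{q_j}(\sigma_{q_i}) \equiv l_{ij} \pmod{p^n}$ for all $i, j$.
\end{defn}
\begin{prop}\label{tower}
If $(q_i)$ realize an unobstructed diagram, then there is a surjection $\rho \colon G_\Q \to \Gamma_n$, unramified outside $p$ and the $q_i$, such that for some $Y_0 \in \fg_{\Z_p}$
\[
p^{-n} \log \rho \equiv \sum_i \chi_{q_i} s_iU_i+ p \chi_0 Y_0 \pmod{p^n}.
\]
\end{prop}
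\begin{proof}
Let $\tau_0$ be an inertia element at $p$ with $\chi_0(\tau_0)=1$, and write $\tau_i= \tau_{q_i}$. By Koch \cite[\S 11.4]{Koch}, the Galois group of the maximal pro-$p$ extension of $\Q$ unramified outside $p$ and the $q_i$ has a pro-$p$ presentation with generators $\tau_0, \tau_i$ and relations
\[
w_i \tau_i w_i^{-1}= \tau_i^{q_i} \qquad (i \in I),
\]
where $w_i$ is a pro-$p$ word representing $\sigma_{q_i}$. Modulo $p^n$, the exponent sum of $\tau_j$ in $w_i$ is $l_{ij}$, and that of $\tau_0$ is $\chi_0(\sigma_{q_i}) \equiv p^{n-1}$.

For $(Y, (s'_j, U'_j)_j) \equiv (0, (s_j, U_j)_j) \pmod{p^n}$, send $\tau_0$ to $\exp(p \ad Y)$ and $\tau_j$ to $\exp(p^n s'_j \ad U'_j)$. These lie in $\Gamma_n$. Let $W_i$ be the image of $w_i$. The relations hold provided that all of
\[
\Psi_i= p^{-n}(W_iU'_i-q_iU'_i)
\]
vanish. We use the following observation. Suppose a word is evaluated on matrices congruent to $1$ modulo $p^n$, and one of them is changed by adding $p^kB$, with $k \geq n$. Then the value changes by $ap^kB$ modulo $p^{k+n}$, where $a$ is the corresponding exponent sum.

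It follows first that $W_i \equiv 1+p^n \ad H_i \pmod{p^{2n}}$, so $\Psi_i \equiv [H_i, U_i]-U_i=0 \pmod{p^n}$. Next add $p^kv$ to the variables, where $k \geq n$ and $v= (Y', (a_j, V_j)_j)$. Then $W_i$ changes by
\[
p^{k+n} \ad\Bigl(Y'+ \sum_j l_{ij}D_j\Bigr) \pmod{p^{k+n+1}},
\]
so $\Psi$ changes by $p^kJ(v)$ modulo $p^{k+1}$. Since $J$ is surjective, successive approximation produces a zero of $\Psi$, and so a homomorphism $\rho$. The formula for $p^{-n} \log \rho$ holds on the generators, with $Y_0=p^{-n}Y$. As the $s_iU_i$ span $\fg_{\Z_p}$, $\rho$ maps onto the Frattini quotient of $\Gamma_n$, hence onto $\Gamma_n$.
\end{proof}
Now let $\fg$ be semisimple, and let $\cA$ be the union of the sets for its simple factors. A diagram for $\fg$ is a disjoint union of diagrams for the simple factors, with $l_{ij}=0$ between different factors. It is unobstructed if each piece is. Working factor by factor, Lemma \ref{triples}(3), Lemma \ref{complete} and Proposition \ref{tower} hold for $\fg$.

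\subsection{Finding auxiliary primes}
Let $T$ be a finite set of primes $q \equiv 1 \pmod{p^n}$, disjoint from $\Sigma$. Let $F_T$ be the field generated by $\mu_{p^{2n}}$, the fields cut out by the $\chi_q$ for $q \in T$, and the $\ell^{1/p^n}$ for $\ell \in \Sigma \cup T$. Put $K_T= F_T(A[p])$.

An element acting as $-1$ on $A[p]$ fixes $\mu_p$, by the Weil pairing. Since $F_T/\Q(\mu_p)$ is a $p$-extension, a suitable $p$-power of this element gives
\begin{equation}\label{iota}
\text{a central element } \iota \in \Gal(K_T/\Q) \text{ that is trivial on $F_T$ and is $-1$ on $A[p]$.}
\end{equation}
\begin{lemma}\label{primes}
Let $a_q, b_q \in \Z/p^n$ be given for $q \in T$. There is $\sigma_0 \in G_\Q$ that acts on $\mu_{p^{2n}}$ by $1+p^n$, satisfies $\chi_q(\sigma_0)=a_q$, acts on $A[p]$ as $-u$ with $u$ unipotent, and has the following property. If $q' \notin \Sigma \cup T$ has a Frobenius element in $G_{K_T} \sigma_0$, then $q'$ is silent, and $\chi_{q'}$ can be chosen so that $\chi_{q'}(\sigma_q)=b_q$ for $q \in T$ and $\chi_{q'}$ is trivial on the decomposition groups at $\Sigma$.
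\end{lemma}
\begin{proof}
Over $\Q(\mu_{p^n})$, the field $F_T$ is the compositum of an abelian extension of $\Q$ and a Kummer extension. Their groups are $\Gal(\Q(\mu_{p^{2n}})/\Q(\mu_{p^n})) \times (\Z/p^n)^T$ and $\mu_{p^n}^{\Sigma \cup T}$. They are linearly disjoint, because $c_\infty$ acts on these groups by $+1$ and $-1$ respectively. Fix a primitive $p^n$-th root of unity $\zeta$. Take the element with first component $(1+p^n, (a_q))$ that multiplies $q^{1/p^n}$ by $\zeta^{b_q}$ for $q \in T$ and fixes $\ell^{1/p^n}$ for $\ell \in \Sigma$. Lift it to an element of $p$-power order in $\Gal(K_T/\Q)$, multiply by $\iota$, and let $\sigma_0$ lift the result.

The prime $q'$ is silent because $-u$ has no fixed vector. Define $\chi_{q'}$, as a character of $(\Z/q')^\times$, by the congruence $x^{(q'-1)/p^n} \equiv \zeta^{\chi_{q'}(x)}$ at the chosen place above $q'$. Then $\sigma_{q'}$ multiplies $\ell^{1/p^n}$ by $\zeta^{\chi_{q'}(\ell)}$, which gives the required values.
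\end{proof}
By the Chebotarev density theorem, every diagram can therefore be realized by silent primes outside $\Sigma$, chosen one at a time. Such a realization extends to any larger diagram.

\section{Forcing Selmer classes not to lift}\label{forcing}
Choose triples in $\cA$ whose vectors $U$ form a basis of $\fg_{\Z_p}$, as Lemma \ref{triples}(3) allows. Take two copies of each, put $s_i=1$, and choose the $l_{ij}$ by expressing $H_i$ in the other copy of the basis. Realize this diagram $I_0$ by a set $T_0= \{q_i\}$ of silent primes outside $\Sigma$, and put
\[
S= \Sigma \cup T_0, \qquad c_0= \sum_{i \in I_0} \chi_{q_i}U_i \colon G_\Q \to \fg_{\Z/p^n}.
\]
We will perturb $c_0$ using further primes. To \emph{adjoin a prime $q$ of type $(H_q, U_q, \alpha_q) \in \cA$} means the following. Add a vertex with this triple, choose $l_{qi}$ for $i \in I_0$ with $\sum l_{qi}U_i=H_q$, let all other $l$'s involving this vertex be zero, and realize it by Lemma \ref{primes}. Let $Q$ be the set of primes adjoined so far. Then $I_0 \cup Q$ is a diagram for \emph{any} values of $s_q$, $q \in Q$. Each $\chi_q$ with $q \in Q$ is trivial on the decomposition groups at $S$.

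Fix $\nu \geq 1$, and suppose $n> \nu$. Fix a decomposition of $A[p]$ into simple modules. A \emph{test} is a triple $(\lambda, s, M)$, where $M$ is one of the simple summands, $\lambda \colon \fg_{\Z_p} \to \Z/p^n$ is linear and not divisible by $p^\nu$, and $s \in \Z/p^n$ is such that
\[
\psi_0= \lambda \circ c_0+s \chi_0 \colon G_\Q \to \Z/p^n
\]
is surjective. Given a test, write $\lambda=p^k \lambda'$ with $\lambda' \not\equiv 0 \pmod p$, so that $k< \nu$, and put
\[
e=p^{n-\nu+k}, \qquad N= M_e(\psi_0), \qquad f= \dim_{\Fp} \End_{G_\Q}(M), \qquad r= \dim_{\Fp} \Sel_p(A/\Q).
\]
In \S\ref{rec} and \S\ref{values} we fix a test and a primitive class $x \in \Sel(N)$.

\subsection{A reciprocity law}\label{rec}
Let $G_S$ be the Galois group of the maximal extension of $\Q$ unramified outside $S$ and $\infty$. Represent $x$ and the classes $y \in \Sel(N^*)$ by cocycles on $G_S$, linearly in $y$. The class $x \cup y \in H^2(G_S, \mu_p)$ is locally trivial everywhere, and this group injects into $\mathrm{Br}(\Q)$. So there are cochains $\vartheta_y$ on $G_S$, linear in $y$, with $d\vartheta_y= x \cup y$. For $\sigma \in G_\Q$ fixing $\mu_p$ and with $\sigma-1$ invertible on $N$, define a linear map $\Phi_\sigma \colon \Sel(N^*) \to \mu_p$ by
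\[
\Phi_\sigma(y)= \langle (\sigma-1)^{-1}x(\sigma),\, y(\sigma) \rangle- \vartheta_y(\sigma).
\]
It is locally constant in $\sigma$.

Let $\eta= \sum_{q \in Q} \eta_q \chi_q \colon G_\Q \to \Fp$, with $\eta_q \in \Fp$. The character $\psi_0+e\eta$ is defined modulo $pe$, so the module $M_{2e}(\psi_0+e\eta)$ makes sense. It is $M_{2e}(\psi_0)$ with the action of $g$ multiplied by $1+ \eta(g)X^e$, and its reduction modulo $X^e$ is $N$. We say that \emph{$x$ lifts along $\eta$} if $x$ is the reduction of a class in $\Sel(M_{2e}(\psi_0+e\eta))$.
\begin{lemma}\label{recip}
There are constants $\varepsilon_q \in \Fp^\times$ such that, whenever $x$ lifts along both $\eta'$ and $\eta''$,
\[
\sum_{q \in Q} \varepsilon_q (\eta'_q- \eta''_q)\, \Phi_{\sigma_q}=0.
\]
\end{lemma}
\begin{proof}
Put $\eta= \eta'- \eta''$. Represent the two lifts by cocycles that reduce to the cocycle $x$, and write their difference as $X^ez$. Then $z$ is an $N$-valued cochain, unramified outside $S \cup Q$, and subtracting the two cocycle identities gives $dz= -\eta \cup x$. For $y \in \Sel(N^*)$,
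\[
w= z \cup y- \eta \cup \vartheta_y
\]
is therefore a $2$-cocycle with values in $\mu_p$. Its local invariants sum to zero. Those outside $S \cup Q$ vanish.

At a prime of $S$ the characters $\eta'$ and $\eta''$ are trivial, so $z$ is a cocycle and $w= z \cup y$. If the prime is not $p$, then $z$ is a coboundary by \eqref{local}. At $p$, the class $X^ez$ dies in $H^1(\Q_p, M_{2e}(\psi_0)^-)$. By \eqref{local}, $z$ then dies in $H^1(\Q_p, N^-)$, and so is orthogonal to $y$. Hence the invariants at $S$ vanish.

At $q \in Q$ we have $x=dx_0$, where $x_0= (\sigma_q-1)^{-1}x(\sigma_q) \in N$. Write
\[
w= (z- \eta \cup x_0) \cup y+ \eta \cup (x_0 \cup y- \vartheta_y).
\]
Here $z- \eta \cup x_0$ is a cocycle, hence a coboundary because $q$ is silent. The cochain $x_0 \cup y- \vartheta_y$ is an unramified cocycle with value $\Phi_{\sigma_q}(y)$ at $\sigma_q$. By local duality the invariant of $w$ at $q$ is $\varepsilon_q \eta_q \Phi_{\sigma_q}(y)$, where $\varepsilon_q \neq 0$ depends only on $\chi_q$, the place above $q$, and a fixed identification of $\mu_p$ with $\frac1p \Z/\Z$.
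\end{proof}

\subsection{The values of $\Phi$}\label{values}
By Lemma \ref{triples}(3), choose $(H, U, \alpha) \in \cA$ with $\lambda'(U) \lambda'(H) \not\equiv 0 \pmod p$. Put
\[
B= p^\nu r+ f(e+1)/2.
\]
\begin{lemma}\label{cut}
Let $\mathcal{Y} \subset \Sel(N^*)$ be a subspace of dimension greater than $B$. Then we can adjoin a prime $q$ of type $(H, U, \alpha)$ such that $\Phi_{\sigma_q}$ is non-zero on $\mathcal{Y}$.
\end{lemma}
\begin{proof}
Let $T= T_0 \cup Q$, and let $\sigma_0$ be the element that Lemma \ref{primes} provides for adjoining such a prime. By Chebotarev it is enough to show that if $\Phi_\sigma$ vanishes on $\mathcal{Y}$ for all $\sigma \in G_{K_T} \sigma_0$, then $\dim \mathcal{Y} \leq B$.

The group $G_{K_T}$ acts trivially on $N$, $N^*$ and $\mu_p$, so $x$ and $y$ restrict to $G_\Q$-equivariant homomorphisms on it. For $h \in G_{K_T}$, the equation $d\vartheta_y= x \cup y$ gives
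\[
\vartheta_y(h\sigma_0)= \vartheta_y(h)+ \vartheta_y(\sigma_0)- \langle x(h), y(\sigma_0) \rangle, \qquad \vartheta_y(h)+ \vartheta_y(h^{-1})= -\langle x(h), y(h) \rangle.
\]
Put $C= (\sigma_0+1)(\sigma_0-1)^{-1}$, acting on $N$. For $y \in \mathcal{Y}$ we obtain
\begin{equation}\label{quad}
0= \Phi_{h\sigma_0}(y)+ \Phi_{h^{-1}\sigma_0}(y)- 2\Phi_{\sigma_0}(y)= \langle Cx(h), y(h) \rangle.
\end{equation}

We next record three facts about $N$. First, some $\gamma \in G_\Q$ acts trivially on $A[p]$ and has $\psi_0(\gamma)=1$. It suffices to see that $\psi_0 \bmod p$ does not factor through $\Gal(\Q(A[p])/\Q)$. If $k=0$, it is ramified at a prime of $T_0$, where $A[p]$ is not. If $k>0$, it is a non-zero multiple of $\chi_0$ and is ramified at $p$. But the image of inertia at $p$ in $\Aut(A[p])$ is an extension of $\Fp^\times$ by an $\Fp$-vector space on which $\Fp^\times$ acts by scalar multiplication, so it has no quotient of order $p$. Now $\gamma$ acts on $N$ as $1+X$. So the Galois submodules of $N$ are stable under $X$, and by Nakayama's lemma they are the $X^jN$.

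Second, the element $\iota$ of \eqref{iota} acts as $-1$ on $N$ and $N^*$. So restriction to $G_{K_T}$ is injective on the $H^1$ of all their subquotients. As $x$ is primitive, it follows that $x(G_{K_T})=N$.

Third, let $N_0= X^\delta N$ be the submodule generated by $CN= (\sigma_0+1)N$. The element $\psi_0(\sigma_0)= \lambda(H)+sp^{n-1}$ has valuation $k$, since $k \leq n-2$. Thus $\sigma_0+1= 1-u(1+X)^{\psi_0(\sigma_0)}$ is non-zero modulo $X^{p^k+1}$, whether or not $u$ is trivial on $M$. Hence $\delta \leq p^k \leq p^\nu$.

Let $y \in \mathcal{Y}$. Replacing $h$ by $hh'$ in \eqref{quad}, with $x(h')=0$, we see that the submodule $y(\ker x|_{G_{K_T}})$ annihilates $CN$, and hence $N_0$. So the formula $b_y(v, x(h))= \langle v, y(h) \rangle$ defines an element $b_y$ of the space $\cB$ of equivariant pairings $N_0 \times N \to \mu_p$. By \eqref{quad} it lies in
\[
\cB_0= \{b \in \cB : b(Cv, v)=0 \text{ for all } v \in N\}.
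\]
If $b_y=0$, then $y$ dies in $H^1(\Q, N_0^*)$, so it comes from $\Sel((N/N_0)^*)$. By Lemma \ref{selmer}(2) that group has dimension at most $\delta r$. It remains to prove that $\dim \cB_0 \leq f(e+1)/2$.

The space $\Hom_{G_\Q}(N, M^*)= \Hom_{G_\Q}(M, M^*)$ has dimension at most $f$. So $\cB= \Hom_{G_\Q}(N, N_0^*)$ has dimension at most $fe$. The operator $\Delta= \gamma- \gamma^{-1}$ acts on $N$ as $X$ times a unit of $R_e$. Let it act on $\cB$ through the first variable. Suppose that $b$ and $\Delta b$ both lie in $\cB_0$, and put $\beta(v, v')= b(Cv, v')$. Then $\beta$ and $\beta(\Delta\, \cdot, \cdot)$ are alternating. Since $\beta$ is $\gamma$-invariant,
\[
\beta(\Delta v, v')= -\beta(v, \Delta v')= \beta(\Delta v', v).
\]
So $\beta(\Delta\, \cdot, \cdot)$ is also symmetric, and therefore zero. The left kernel of $b$ is a submodule containing $\Delta CN$, so it contains $XN_0$. Such $b$ lie in $\Hom_{G_\Q}(N, M^*)$. Thus the kernel of $\Delta \colon \cB_0 \to \cB/\cB_0$ has dimension at most $f$, and $2 \dim \cB_0 \leq fe+f$.
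\end{proof}

\subsection{Choosing the ramification}
\begin{prop}\label{steer}
Fix $\nu$, and let $n$ be sufficiently large. We can adjoin a finite set of primes $Q$ and choose $s_q \in p^{n-\nu} \Z$ so that
\[
c= c_0+ \sum_{q \in Q} \chi_q s_qU_q
\]
has the following property. If $\lambda$ is not divisible by $p^\nu$ and $\psi= \lambda \circ c+s\chi_0$ is surjective, then $\Sel(A[p] \otimes R_{2p^{n-1}}(\psi))$ contains no primitive class.
\end{prop}
\begin{proof}
There are finitely many pairs consisting of a test and a primitive class $x$. For each pair, apply Lemma \ref{cut} repeatedly. We obtain a set $Q$ such that, for every pair, the forms $\Phi_{\sigma_q}$ with $\lambda'(U_q) \not\equiv 0 \pmod p$ have a common kernel of dimension at most $B$.

Put $s_q= p^{n-\nu}t_q$, with the $t_q \in \{0, \ldots, p-1\}$ independent and uniformly distributed. For a given test,
\[
\lambda \circ c+s\chi_0 \equiv \psi_0+e\eta \pmod{pe}, \qquad \eta_q= t_q \lambda'(U_q).
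\]
By Lemma \ref{recip}, the vectors $t \in \Fp^Q$ for which a given primitive $x$ lifts along $\eta$ lie in one fibre of a linear map of rank at least $\dim \Sel(N^*)-B$. By Lemma \ref{selmer}(1), the probability that $x$ lifts is at most $p^B/\#\Sel(N)$.

The ring $\End_{G_\Q}(M)$ is a field with $p^f$ elements, so $\End_{G_\Q}(M)[X]/X^e$ has at least $p^{f(e-1)}$ units. They act on the primitive classes and preserve the property of lifting along $\eta$. The action is free, because $X^{e-1}x \neq 0$ for primitive $x$ by Lemma \ref{selmer}(2). So the probability that some primitive class lifts is at most
\[
p^{B-f(e-1)}= p^{p^\nu r-f(e-3)/2} \leq p^{p^\nu r-(p^{n-\nu}-3)/2}.
\]
There are at most $2 \dim A \cdot p^{n(\dim \fg+1)}$ tests. For large $n$ the product of these two numbers is less than $1$, so for some $t$ no primitive class lifts in any test.

Finally let $\psi$ be as in the statement. Then $\psi_0 \equiv \psi \pmod p$ is surjective. A primitive class for $\psi$ would have a primitive component in some summand $M$. Since $e \leq p^{n-1}$, reducing this component modulo $X^{2e}$ would give a lift of a primitive class in the test $(\lambda, s, M)$.
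\end{proof}

\section{Application to Mordell--Weil groups}\label{application}
\begin{proof}[Proof of Theorem \ref{main}]
Take $p>[K:\Q]$ and unramified in $K$. Then $K$ is linearly disjoint from every pro-$p$ extension of $\Q$. Replacing $A$ by $\Res_{K/\Q}A$ preserves (a) and (b), as well as the Mordell--Weil and Selmer groups in question. So we may assume that $K= \Q$, and for large $p$ Hypothesis \ref{hyp} holds.

In case (1), put $\nu=1$. In case (2), the groups $\Sel_p(A/F)$ for the layers $F$ of $\Q_{\cyc}$ inject into the finite group $\Sel_{p^\infty}(A/\Q_{\cyc})[p]$. Choose $\nu$ so that $p^\nu$ exceeds its dimension.

For large $n$, take the diagram $I_0 \cup Q$ and the homomorphism $c$ of Proposition \ref{steer}. Enlarge the diagram by Lemma \ref{complete}, and realize the new vertices by silent primes. Proposition \ref{tower} gives a surjection $\rho \colon G_\Q \to \Gamma_n$, unramified outside $p$ and finitely many silent primes, with $p^{-n} \log \rho \equiv c+p\chi_0Y_0 \pmod{p^n}$. Let $L$ be the field cut out by $\rho$ in case (1), and by $(\rho, \chi_0)$ in case (2). The elements $\rho(\tau_q)$ generate $\Gamma_n$ and $\chi_0(\tau_q)=0$, so $\cG= \Gal(L/\Q)$ is $\Gamma_n$ or $\Gamma_n \times \Z_p$ respectively. As $p$ is odd, $L$ is totally real.

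Put $m=2p^{n-1}$. We claim that for no surjection $\psi \colon \cG \to \Z/p^n$ does $\Sel(A[p] \otimes R_m(\psi))$ contain a primitive class. Such a $\psi$ has the form $\lambda \circ c+s\chi_0$. If $p^\nu \nmid \lambda$, which is automatic in case (1), the claim is Proposition \ref{steer}. Otherwise $\psi \bmod p^\nu$ cuts out the $\nu$-th layer $F$ of $\Q_{\cyc}$. A primitive class, reduced modulo $X^{p^\nu}$, would give an injection $R_{p^\nu}(\psi)^\vee \to \Sel_p(A/F)$, contrary to the choice of $\nu$.

Let $L_n$ be the fixed field of $\cG_n$, and let $F$ be a finite Galois extension of $\Q$ with $L_n \subset F \subset L$. Let $\mathcal{T}$ be the Tate module of $\Sel_{p^\infty}(A/F)$. Since $A(F)[p]=0$, we have
\[
A(F) \otimes \Z_p \subset \mathcal{T}, \qquad \mathcal{T}/p\mathcal{T} \subset \Sel_p(A/F).
\]
Suppose that $\cG_n$ acts non-trivially on $\mathcal{T}$. As $p \geq 5$, we have $m \leq p^n/2$. Proposition \ref{lattice}, applied to $\Hom(\mathcal{T}, \Z_p)$, then gives an injection $R_m(\psi)^\vee \to \mathcal{T}/p\mathcal{T}$ with $\psi$ surjective. By Lemma \ref{selmer}(3) this is a primitive class, contradicting the claim. So $\cG_n$ acts trivially on $\mathcal{T}$. It follows that the Selmer corank over $F$ equals that over $L_n$, and that $A(L) \otimes \Q= A(L_n) \otimes \Q$.

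It remains to treat the torsion. We have $A(L)[p]=0$. For $\ell \neq p$, the pro-$p$ group $\cG$ acts on $A(L)[\ell^\infty]$ through a finite quotient, because the automorphism group of $A(L)[\ell^\infty]$ is virtually pro-$\ell$. So $A(L)[\ell^\infty]$ is defined over a number field and is finite. For large $\ell$ we have $A(L)[\ell]=0$, by Lemma \ref{balanced} applied to $\ell$, since $c_\infty$ acts trivially on this submodule. Hence the torsion subgroup of $A(L)$ is finite, of order $t$ say. For $P \in A(L)$ and $g \in \cG_n$ the point $gP-P$ is torsion, so $tA(L) \subset A(L_n)$. Therefore $A(L)$ is finitely generated.
\end{proof}
\begin{proof}[Proof of Corollary \ref{ell}]
Let $E/K$ be an elliptic curve. By a theorem of Serre (see \cite[Th\'eor\`eme 3]{Win}), there is $b \geq 1$ such that, for every $p$, the image of $G_\Q$ on the $p$-adic Tate module of $\Res_{K/\Q}E$ contains the $b$-th powers of all scalars in $\Z_p^\times$. Let $p$ be a large prime that splits completely in the Galois closure of $K(E[3], \mu_{2b})$. Then $-1$ is a $b$-th power modulo $p$, which gives (b). For $v \mid p$ the trace of Frobenius satisfies $a_v \equiv 2 \pmod 3$ and $|a_v| \leq 2\sqrt{p}<p-1$. So $a_v \not\equiv 0, 1 \pmod p$, which gives (a).
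\end{proof}
\begin{proof}[Proof of Corollary \ref{h10}]
Apply Corollary \ref{ell} to an elliptic curve $E/\Q$ of positive rank. Then $E(L)=E(F)$ for some number field $F \subset L$. Mazur, Rubin and Shlapentokh \cite[Theorem 1.1]{MRS} prove that $\cO_F$ is diophantine in $\cO_L$ whenever $L$ is totally real and some abelian variety $A/F$ has $A(F)$ infinite and $A(L)/A(F)$ torsion. By Denef \cite{Den}, $\Z$ is diophantine in the ring of integers of every totally real number field. So $\Z$ is diophantine in $\cO_L$, and the last assertion follows from the unsolvability of Hilbert's tenth problem over $\Z$.
\end{proof}

\end{document}
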